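\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\fl}{(-\Delta)^s}
\renewcommand{\d}{\mathop{}\!\mathrm{d}}
\newcommand{\ds}[1]{|\mathrm{d}_s #1|^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PV}{\mathrm{P.V.}}

\title[The critical dimension for the fractional Allen-Cahn system]{The critical dimension in a De Giorgi type problem for the fractional Allen-Cahn system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
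We find, for every $s\in(0,1)$, the exact critical dimension in a De Giorgi type problem for the system $\fl u=(1-|u|^2)u$ in $\R^n$. Bounded solutions with a positive component are minimizers. We prove that they are constant if $n\le n_s$, and we construct nonconstant ones if $n>n_s$. The number $n_s$ is explicit and takes the values $3$, $4$, $5$, and $6$ as $s$ increases. The same dimension is critical for stable solutions with sufficiently many components.

As an application, we obtain the optimal bound on the dimension of the singular set of minimizing fractional harmonic maps into a hemisphere, or into a sphere of large dimension.

The main tool is a spectral inequality that replaces the Bochner and Simons formulas. It also applies to stable nonlocal minimal cones, and gives a criterion for their flatness in terms of the spectral gap of the link.
\end{abstract}

\maketitle

\section{Introduction}

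The conjecture of De Giorgi belongs to a family of problems with a common structure. A sign condition forces a solution to minimize the energy, minimizers are trivial in low dimensions, and nontrivial ones appear beyond a critical dimension. For nonlocal equations, the first step is well understood: Cabr\'e, Erneta, and Felipe-Navarro~\cite{CEF} constructed a calibration which shows that monotone solutions of
\begin{equation}\label{eq:scalar}
\fl u=u-u^3\quad\text{in }\R^n
\end{equation}
are minimizers among the functions lying between their two limits. The critical dimension is much less understood. In the local theory it is found with the formulas of Bochner and Simons, which have no equally effective nonlocal counterpart.

In this paper we find the critical dimension, for all $s\in(0,1)$, for the vectorial form of~\eqref{eq:scalar}:
\begin{equation}\label{eq:system}
\fl u=(1-|u|^2)\,u\quad\text{in }\R^n,\qquad u\colon\R^n\to\R^N .
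\end{equation}
This is also known as the fractional Ginzburg-Landau system. Throughout the paper $n\ge2$, and
\[
\fl u(x)=\PV\int_{\R^n}\big(u(x)-u(y)\big)K(x-y)\d y,\qquad K(z):=c_{n,s}|z|^{-n-2s},
\]
with $c_{n,s}$ chosen so that the symbol is $|\xi|^{2s}$. The energy in a bounded domain $\Omega$ is
\[
\E(w):=\frac14\iint_{Q(\Omega)}|w(x)-w(y)|^2K(x-y)\d x\d y+\frac14\int_\Omega(1-|w|^2)^2\d x,
\]
where $Q(\Omega):=(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)$. A solution of~\eqref{eq:system} is a \emph{minimizer} if, in every bounded domain, it minimizes $\E$ among maps with its own exterior values. It is \emph{stable} if the second variation of $\E$ is nonnegative; see~\eqref{eq:stable}.

\subsection{The scalar and the local theories}

For $s\ge1/2$, minimizers of~\eqref{eq:scalar} are governed at large scales by classical minimal surfaces; see \cite{CabreCinti,FigalliSerra,Savin}. For $s<1/2$ they are governed by the nonlocal minimal surfaces of~\cite{CRS}, and their one-dimensional symmetry follows from the flatness of minimizing nonlocal cones~\cite{DSV}.

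These cones are flat in $\R^2$ \cite{SV}. They are flat in $\R^3$ when the order of the perimeter is close to $0$ \cite{Tsiamis}, and up to $\R^7$ when it is close to $1$; see \cite{CV}, and \cite{CCS,DSTV} for the stable case. In the other direction, the Simons cone in $\R^8$ is minimizing for every order \cite{dPW} (see also \cite{NP}), and singular minimizers can already occur in $\R^7$ \cite{Palatucci}. Thus the critical dimension depends on the order. As far as we know, it has been identified only for orders close to $1$.

For the system~\eqref{eq:system}, the objects seen at large scales are the sphere-valued fractional harmonic maps studied in \cite{MS,MP,MPS}. In the local case $s=1$, Schoen and Uhlenbeck~\cite{SU} and Giaquinta and Sou\v{c}ek~\cite{GS} proved that minimizing harmonic maps into a closed hemisphere are smooth for $n\le6$. The paper~\cite{SU} also reaches this dimension for maps into spheres of large dimension; see also~\cite{LW}. The bound is optimal by the work of J\"ager and Kaul~\cite{JK}.

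\subsection{The critical dimension for the system}

For~\eqref{eq:scalar}, monotonicity provides a positive solution of the linearized equation. For~\eqref{eq:system}, this role is played by the condition
\begin{equation}\label{eq:positive}
u_N>0\quad\text{in }\R^n .
\end{equation}
Indeed, $u_N$ is then a positive solution of the equation linearized in an additional direction of the target. Condition~\eqref{eq:positive} is also the one satisfied by the Gauss map of a graph.

The answer depends on the two constants
\begin{equation}\label{eq:constants}
\Lambda_{n,s}:=4^s\,\frac{\Gamma(\frac12+s)\,\Gamma(\frac{n+1}2)}{\Gamma(\frac12)\,\Gamma(\frac{n+1}2-s)}
\qquad\text{and}\qquad
H_{n,s}:=4^s\,\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.
\end{equation}
The first is the spectral gap of $\fl$ on homogeneous functions of degree zero. The second is the best constant in the fractional Hardy inequality. We show in Appendix~\ref{app:dimension} that $\Lambda_{n,s}>H_{n,s}$ if and only if $n\le n_s$, where
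\begin{equation}\label{eq:ns}
n_s=\begin{cases}
3&\text{if }0<s\le s_4,\\
4&\text{if }s_4<s\le s_5,\\
5&\text{if }s_5<s\le s_6,\\
6&\text{if }s_6<s<1,
\end{cases}
\end{equation}
and $s_n$ is the only root in $(0,1)$ of $\Lambda_{n,s}=H_{n,s}$.\footnote{Numerically, $s_4\approx0.05$, $s_5\approx0.36$, and $s_6\approx0.70$. These values are not used in the proofs.} For the half-Laplacian, $n_{1/2}=5$. When $n\le n_s$ we set
\[
N_{n,s}:=1+\frac{4\Lambda_{n,s}}{\Lambda_{n,s}-H_{n,s}} .
\]

The following is our main result.

\begin{theorem}\label{thm:main}
Let $s\in(0,1)$ and $n\ge2$.
\begin{enumerate}[label={\rm(\alph*)}]
\item Every bounded solution of~\eqref{eq:system} satisfying~\eqref{eq:positive} is a minimizer.
\item Let $n\le n_s$. Then every bounded solution of~\eqref{eq:system} satisfying~\eqref{eq:positive} is constant. If $N>N_{n,s}$, every bounded stable solution of~\eqref{eq:system} is constant.
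\item Let $n>n_s$ and $N\ge n+1$. Then, for every $t\in(0,1)$, there is a bounded nonconstant solution of~\eqref{eq:system} satisfying~\eqref{eq:positive} and $u(0)=te_N$. It is a minimizer, and hence stable.
\end{enumerate}
\end{theorem}

Part (b) requires no energy bound, no symmetry, and no condition at infinity. Part~(c) includes the borderline cases $\Lambda_{n,s}=H_{n,s}$. The dimension $n_s$ is optimal, but we do not claim that the number of components $N_{n,s}$ is.

\subsection{A substitute for the Simons inequality}

Part (b) rests on the classification of homogeneous sphere-valued solutions $v$. In the local theory, one tests stability with $|\nabla v|$, or with the norm of the second fundamental form, and this requires differentiating the equation. We use instead the test function
\begin{equation}\label{eq:test}
g=|v-a|,
\end{equation}
where $a$ is the average of $v$ on the unit sphere. Two facts make it work. The equation says that $v$ has zero average with respect to its own energy density. Moreover, the distance to a point $a$ of the unit ball has Lipschitz constant at most $|a|$ on the unit sphere. Together they show that the Jacobi operator has an eigenvalue at or below minus the spectral gap, with no loss in the constant.

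This argument does not use that the domain is flat. Hence it also applies to the Gauss map of a nonlocal minimal cone. In Section~\ref{sec:cones} we attach to the link $M$ of any $n$-dimensional cone a spectral gap $\Lambda(M)$ and a Hardy constant $H(M)$. They are equal to $\Lambda_{n,s}$ and $H_{n,s}$ when the cone is a hyperplane.

\begin{theorem}\label{thm:minimalcones}
Let $\alpha\in(0,1)$ and $s=(1+\alpha)/2$. Let $E\subset\R^{n+1}$ be a nontrivial cone, smooth away from the origin, which is stationary and stable for the fractional $\alpha$-perimeter. Let $M=\partial E\cap\Sp^n$. If $\Lambda(M)>H(M)$, then $E$ is a halfspace.
\end{theorem}

We do not prove the inequality $\Lambda(M)>H(M)$ for general links. For this reason, \emph{the present paper does not settle the conjecture of De Giorgi for the scalar equation~\eqref{eq:scalar}}. The missing estimate is a nonlocal version of the eigenvalue bound of Choi and Wang~\cite{CW}; see Remark~\ref{rem:local}.

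\subsection{An application to fractional harmonic maps}

A map $u\colon\R^n\to\Sp^{N-1}$ is a \emph{minimizing $s$-harmonic map} in $\Omega$ if the first term of $\E(u)$ is finite and is not decreased by any sphere-valued perturbation compactly supported in $\Omega$.

Millot, Pegon, and Schikorra~\cite{MPS} proved that such a map is smooth outside a closed set $\operatorname{sing}(u)$ of dimension at most $n-2$. For $s=1/2$ and $N\ge3$, Millot and Pegon~\cite{MP} obtained the bound $n-3$, and it is asked in~\cite{MPS} whether this improvement persists for $s\ne1/2$. For hemispheres and for large spheres, we obtain the optimal bound for every $s$.

\begin{theorem}\label{thm:harmonic}
Let $s\in(0,1)$, $n\ge2$, and $2\le m\le n_s$. Let $u\colon\R^n\to\Sp^{N-1}$ be a minimizing $s$-harmonic map in $\Omega$. Assume that $u_N\ge0$ a.e.\ in $\R^n$, or that $N>N_{m,s}$.

Then $u$ is smooth in $\Omega$ if $n\le m$, while $\dim_{\mathcal H}\operatorname{sing}(u)\le n-m-1$ if $n>m$.

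Moreover, if $n>n_s$ and $N\ge n_s+2$, the map $(x'/|x'|,0)$, where $x'=(x_1,\dots,x_{n_s+1})$, is minimizing in every bounded domain. Its singular set has dimension $n-n_s-1$.
\end{theorem}

For instance, for $s=1/2$ and these targets, the optimal bound is $n-6$.

\subsection{Outline of the article}

Section~\ref{sec:cones} contains the spectral inequality and the proof of Theorem~\ref{thm:minimalcones}. In Section~\ref{sec:calibration} we prove Theorem~\ref{thm:main}~(a) and derive a scalar inequality from stability. Parts (b) and (c) are proved in Sections~\ref{sec:liouville} and~\ref{sec:existence}. Section~\ref{sec:harmonic} deals with harmonic maps. In Appendix~\ref{app:dimension} we compare the constants~\eqref{eq:constants}.

\section{A spectral inequality on cones}\label{sec:cones}

In this section we prove the inequality behind our classification results. We work on a general cone, so as to treat $\R^n$ and nonlocal minimal cones together.

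Let $M$ be a smooth closed $(n-1)$-dimensional submanifold of the unit sphere of a Euclidean space. It need not be connected. Let $\Sigma=\{r\theta:r>0,\ \theta\in M\}$. For scalar or vector-valued functions on $\Sigma$ we write
\begin{gather*}
\langle f,h\rangle:=\frac12\iint_{\Sigma\times\Sigma}\big(f(x)-f(y)\big)\cdot\big(h(x)-h(y)\big)K(x-y)\d x\d y,\\
[f]^2:=\langle f,f\rangle,\qquad
\ds f(x):=\frac12\int_\Sigma|f(x)-f(y)|^2K(x-y)\d y,
\end{gather*}
where the integrals are taken with respect to Hausdorff measure. In the later sections this notation is used with $\Sigma=\R^n\setminus\{0\}$. We also set
\[
\gamma:=\frac{n-2s}{2}>0 .
\]

Functions on $M$ are identified with their homogeneous extensions of degree zero. For these, $\ds f(r\theta)=r^{-2s}\ds f(\theta)$. Let $\bar f$ denote the average of $f$ on $M$, and define
\begin{gather*}
D(f):=\int_M\ds f,\qquad
\Lambda(M):=\inf\Big\{D(f):\ f\in L^2(M),\ \int_M|f-\bar f|^2=1\Big\},\\
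H(M):=\sup_{\theta\in M}\int_M\int_0^1K(\theta-t\theta')\,t^{2s-1}(1-t^\gamma)^2\d t\d\theta'<\infty .
\end{gather*}

\begin{proposition}\label{prop:key}
Let $v\colon M\to\Sp^{N-1}$ be nonconstant, with $D(v)<\infty$, and let $\tau\in(1/2,1]$. Assume that, for every $\zeta=\zeta(r)$ in $C^\infty_c((0,\infty))$,
\begin{equation}\label{eq:radialEL}
\langle v,\zeta\rangle=\int_\Sigma\ds v\,v\,\zeta ,
\end{equation}
and that
\begin{equation}\label{eq:taustab}
\tau\int_\Sigma\ds v\,\phi^2\le[\phi]^2
\end{equation}
for all functions of the form $\phi=|v-a|\,\zeta(r)$ with $a\in\R^N$. Then
\[
(2\tau-1)\,\Lambda(M)\le H(M).
\]
\end{proposition}

\begin{proof}
We will use repeatedly that $K(r\theta-r'\theta')$ does not change when $r$ and $r'$ are exchanged while $\theta$ and $\theta'$ are kept fixed.

\emph{Step 1. The angular test function.}
The integral defining $\langle v,\zeta\rangle$ converges absolutely by the Cauchy-Schwarz inequality. Its integrand is odd under the exchange of $r$ and $r'$, and hence it vanishes. By~\eqref{eq:radialEL},
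\[
\int_M\ds v\,v=0 .
\]
Let $a=\bar v$, so that $|a|\le1$, and let $g=|v-a|$. Since $g^2=1+|a|^2-2a\cdot v$, we obtain
\begin{equation}\label{eq:potential}
\int_M\ds v\,g^2=(1+|a|^2)\,D(v).
\end{equation}

If $a\neq0$, the constraint $|v|=1$ gives
\[
g=\Big|\,|a|\,v-\frac a{|a|}\Big| ,
\]
as one sees by squaring both sides. Therefore $|g(x)-g(y)|\le|a|\,|v(x)-v(y)|$, which also holds when $a=0$. Thus $D(g)\le|a|^2D(v)$. Combining this with~\eqref{eq:potential}, and applying the definition of $\Lambda(M)$ to each component of $v$, we get
\begin{equation}\label{eq:lower}
\tau\int_M\ds v\,g^2-D(g)\ge\big(\tau-(1-\tau)|a|^2\big)D(v)\ge(2\tau-1)\,\Lambda(M)\int_Mg^2 .
\end{equation}

\emph{Step 2. The radial test function.}
Let $\zeta(r)=r^{-\gamma}\eta(\log r)$, where $0\le\eta\in C_c^\infty(\R)$ and $\|\eta\|_{L^2}=1$. Then $\int_0^\infty\zeta^2r^{n-1-2s}\d r=1$. The average of the two numbers
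\[
\big(g(\theta)\zeta(r)-g(\theta')\zeta(r')\big)^2\quad\text{and}\quad\big(g(\theta)\zeta(r')-g(\theta')\zeta(r)\big)^2
\]
is
\[
\zeta(r)\zeta(r')\big(g(\theta)-g(\theta')\big)^2+\frac{g(\theta)^2+g(\theta')^2}{2}\big(\zeta(r)-\zeta(r')\big)^2 .
\]
Accordingly, $[g\zeta]^2=I_1+I_2$. Since $2\zeta(r)\zeta(r')\le\zeta(r)^2+\zeta(r')^2$, we have
\[
I_1\le\int_\Sigma\ds g\,\zeta^2=D(g).
\]

In $I_2$ we restrict to $r'=tr<r$ by symmetry. This gives
\[
I_2=\int_Mg(\theta)^2\int_M\int_0^1K(\theta-t\theta')\,t^{n-1}A(t)\d t\d\theta'\d\theta,
\]
where
\begin{align*}
A(t)&=\big\|\eta-t^{-\gamma}\eta(\cdot+\log t)\big\|_{L^2}^2
=(1-t^{-\gamma})^2+t^{-\gamma}\|\eta-\eta(\cdot+\log t)\|^2_{L^2}\\
&\le(1-t^{-\gamma})^2+t^{-\gamma}(\log t)^2\,\|\eta'\|_{L^2}^2 .
\end{align*}
Now $t^{n-1}(1-t^{-\gamma})^2=t^{2s-1}(1-t^\gamma)^2$. Moreover, the function $K(\theta-t\theta')\,t^{n-1-\gamma}(\log t)^2$ is integrable in $(\theta',t)\in M\times(0,1)$, uniformly in $\theta$. It follows that
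\[
I_2\le\big(H(M)+C\|\eta'\|^2_{L^2}\big)\int_Mg^2 .
\]
By dilating $\eta$, we can make $\|\eta'\|_{L^2}$ arbitrarily small. Hence~\eqref{eq:taustab} yields
\[
\tau\int_M\ds v\,g^2\le D(g)+H(M)\int_Mg^2 .
\]
Since $v$ is nonconstant, $g\not\equiv0$, and the result follows from~\eqref{eq:lower}.
\end{proof}

Next, we compute the two constants for the flat cone.

\begin{lemma}\label{lem:flat}
We have $\Lambda(\Sp^{n-1})=\Lambda_{n,s}$ and $H(\Sp^{n-1})=H_{n,s}$.
\end{lemma}

\begin{proof}
The integral defining $H(\Sp^{n-1})$ is the best constant in the Hardy inequality
\begin{equation}\label{eq:hardy}
H_{n,s}\int_{\R^n}\frac{\phi^2}{|x|^{2s}}\le[\phi]^2 .
\end{equation}
See \cite[Theorem~1.1]{FS} for this integral expression, and~\cite{Herbst} for the value~\eqref{eq:constants}.

Let $Y_j$ be a spherical harmonic of degree $j\ge1$, extended with homogeneity zero. The formula for the fractional Laplacian of a power times a harmonic polynomial (see~\cite{DKK}) gives, for $x\neq0$,
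\begin{equation}\label{eq:powers}
\fl|x|^{-\gamma}=H_{n,s}|x|^{-\gamma-2s}\qquad\text{and}\qquad \fl Y_j=\lambda_j|x|^{-2s}Y_j,
\end{equation}
with
\[
\lambda_j=4^s\,\frac{\Gamma(\frac j2+s)\,\Gamma(\frac{n+j}2)}{\Gamma(\frac j2)\,\Gamma(\frac{n+j}2-s)} .
\]
Since $\Gamma(y+s)/\Gamma(y)$ is increasing in $y>0$, we have $\lambda_j\ge\lambda_1=\Lambda_{n,s}$.

Let $f=\bar f+\sum_{j\ge1} f_j$ be a finite sum of spherical harmonics. Then $f^2$ is also such a sum, so $\fl(f^2)$ has zero mean on $\Sp^{n-1}$. From the identity
\begin{equation}\label{eq:carre}
\ds f=f\cdot\fl f-\tfrac12\fl|f|^2
\end{equation}
we deduce that
\[
D(f)=\sum_{j\ge1}\lambda_j\|f_j\|_{L^2}^2\ge\Lambda_{n,s}\|f-\bar f\|^2_{L^2},
\]
with equality for $f=Y_1$.

For a general $f$, we average its rotations against an approximate identity on $SO(n)$ made of nonnegative polynomials. This produces finite sums of spherical harmonics which converge to $f$ in $L^2$. By convexity, it does not increase $D$.
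\end{proof}

We denote by $\T$ the space of bounded, compactly supported functions in $H^s(\R^n)$, scalar or vector-valued. A map $v\colon\R^n\to\Sp^{N-1}$ with $\ds v\in L^1_{\rm loc}$ is \emph{weakly $s$-harmonic} if
\begin{equation}\label{eq:weak}
\langle v,\xi\rangle=\int_{\R^n}\ds v\,v\cdot\xi
\end{equation}
for all $\xi\in C_c^\infty(\R^n;\R^N)$. By mollification, \eqref{eq:weak} then holds for all $\xi\in\T$.

\begin{corollary}\label{cor:homogeneous}
Let $v\colon\R^n\to\Sp^{N-1}$ be weakly $s$-harmonic and homogeneous of degree zero. Assume that~\eqref{eq:taustab} holds for all $\phi\in C^\infty_c(\R^n)$, where $\tau\le1$ and $(2\tau-1)\Lambda_{n,s}>H_{n,s}$. Then $v$ is constant.
\end{corollary}

\begin{proof}
By mollification and Fatou's lemma, \eqref{eq:taustab} holds for all $\phi\in\T$. The functions $|v-a|\zeta$ belong to $\T$. Thus Proposition~\ref{prop:key} and Lemma~\ref{lem:flat} apply.
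\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimalcones}]
Let $\nu$ be the outer unit normal to $\Sigma=\partial E\setminus\{0\}$, and note that $n+2s=(n+1)+\alpha$. By the second variation formula of \cite{FFMMM,DdPW}, stability means that
\[
\int_\Sigma\ds\nu\,\phi^2\le[\phi]^2\quad\text{for all }\phi\in C^\infty_c(\Sigma).
\]
By approximation, the same holds for Lipschitz functions with compact support in $\Sigma$.

Since the nonlocal mean curvature vanishes, the components of $\nu$ are Jacobi fields \cite{CabreCozzi,DdPW}:
\[
\PV\int_\Sigma\big(\nu(x)-\nu(y)\big)K(x-y)\d y=\ds\nu(x)\,\nu(x).
\]
This gives~\eqref{eq:radialEL}. By Proposition~\ref{prop:key} with $\tau=1$, the normal $\nu$ is constant. As $x\cdot\nu=0$ on $\Sigma$, the cone $E$ is a halfspace.
\end{proof}

\begin{remark}\label{rem:local}
The same argument works with $D(f)=\int_M|\nabla f|^2$. It shows that the link of a nonflat, classical, stable minimal cone in $\R^{n+1}$ satisfies $\lambda_1(-\Delta_M)\le(n-2)^2/4$. The bound $\lambda_1(-\Delta_M)\ge(n-1)/2$ of~\cite{CW} then gives flatness up to $\R^5$ without the Simons identity. The value $n-1$, conjectured by Yau, would give the full range of~\cite{Simons}.
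\end{remark}

\section{Minimality and stability for the system}\label{sec:calibration}

In this section we prove Theorem~\ref{thm:main}~(a) and extract a scalar inequality from each of the two hypotheses in part~(b). From now on we write
\[
\rho:=1-|u|^2 .
\]

Bounded solutions of~\eqref{eq:system} are smooth and have bounded derivatives, by the standard regularity theory~\cite{FRRO}. They also satisfy $|u|\le1$. Indeed, after passing to a limit of translations, we may assume that $|u|$ attains its supremum. At a maximum point, \eqref{eq:carre} gives $\rho|u|^2\ge\frac12\fl|u|^2\ge0$.

The next lemma is the fractional version of a well-known argument; see~\cite{INSZ2}. Weak solutions in $\Omega$ are tested against the functions in $\T$ which vanish in $\Omega^c$.

\begin{lemma}\label{lem:calibration}
Let $u$ be a weak solution of $\fl u=\rho u$ in a bounded domain $\Omega$, with finite energy and $|u|\le1$ in $\R^n$. Let $w=u+\xi$, where $\xi\in\T$ vanishes in $\Omega^c$. Then
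\begin{equation}\label{eq:excess}
\E(w)-\E(u)=\frac12\Big([\xi]^2-\int_\Omega\rho|\xi|^2\Big)+\frac14\int_\Omega\big(|w|^2-|u|^2\big)^2 .
\end{equation}

Assume, in addition, that $h:=u_N$ is positive in $\R^n$ and that $\inf_\Omega h>0$. Then
\begin{equation}\label{eq:picone}
[\xi]^2-\int_\Omega\rho|\xi|^2=\frac12\iint h(x)h(y)\Big|\frac{\xi(x)}{h(x)}-\frac{\xi(y)}{h(y)}\Big|^2K(x-y)\d x\d y,
\end{equation}
and $u$ is the unique minimizer of $\E$ with its exterior values.
\end{lemma}

\begin{proof}
The first term of the energy changes by
\[
\langle u,\xi\rangle+\tfrac12[\xi]^2=\int_\Omega\rho\,u\cdot\xi+\tfrac12[\xi]^2 .
\]
The second changes by $\int_\Omega(-\frac12\rho\delta+\frac14\delta^2)$, where $\delta=|w|^2-|u|^2=2u\cdot\xi+|\xi|^2$. Adding the two gives~\eqref{eq:excess}.

Expanding the square, we see that the right-hand side of~\eqref{eq:picone} equals $[\xi]^2-\langle h,|\xi|^2/h\rangle$. The equation for $h$ then gives~\eqref{eq:picone}. Its right-hand side vanishes only if $\xi/h$ is constant, that is, if $\xi=0$.

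Finally, it is enough to consider competitors with $|w|\le1$. Any other competitor has its energy strictly decreased by the projection onto the closed unit ball.
\end{proof}

This proves Theorem~\ref{thm:main}~(a). In the terminology of~\cite{CEF}, subtracting from $\E(w)$ the two nonnegative terms in~\eqref{eq:excess}--\eqref{eq:picone} produces a calibration for $u$.

A bounded solution of~\eqref{eq:system} is stable if
\begin{equation}\label{eq:stable}
[\xi]^2-\int_{\R^n}\rho|\xi|^2+2\int_{\R^n}(u\cdot\xi)^2\ge0\quad\text{for all }\xi\in\T .
\end{equation}
As in~\cite{SU}, we average this inequality over the conformal vector fields of the target.

\begin{lemma}\label{lem:average}
Let $u$ be a bounded stable solution of~\eqref{eq:system}, and let $k=N-1\ge1$. Then, for every scalar $\phi\in\T$,
\begin{equation}\label{eq:average}
\int_{\R^n}\rho\,\phi^2\le[\phi]^2+\frac1k\int_{\R^n}\Big(2\ds u+\frac12\ds\rho+2\rho^2|u|^2\Big)\phi^2 .
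\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi=I-u\otimes u$. Its Frobenius norm satisfies $|\Pi|^2=k+\rho^2\ge k$. Set $P=\Pi/|\Pi|$ and $\xi_i=\phi Pe_i$. Then
\[
\sum_i|\xi_i|^2=\phi^2\qquad\text{and}\qquad\sum_i(u\cdot\xi_i)^2\le\frac1k\rho^2|u|^2\phi^2 .
\]
Since $|P|=1$,
\[
\sum_i|\xi_i(x)-\xi_i(y)|^2=\big(\phi(x)-\phi(y)\big)^2+\phi(x)\phi(y)\,|P(x)-P(y)|^2 .
\]
Write $b=u(x)+u(y)$ and $c=u(x)-u(y)$. Then $\Pi(y)-\Pi(x)=\frac12(b\otimes c+c\otimes b)$, and therefore
\begin{align*}
|P(x)-P(y)|^2&\le\frac{|\Pi(x)-\Pi(y)|^2}{|\Pi(x)|\,|\Pi(y)|}\le\frac{|b|^2|c|^2+(b\cdot c)^2}{2k}\\
&\le\frac1k\Big(2|u(x)-u(y)|^2+\frac12|\rho(x)-\rho(y)|^2\Big).
\end{align*}
We now add the inequalities~\eqref{eq:stable} for $\xi_1,\dots,\xi_N$, and use that $2\phi(x)\phi(y)\le\phi(x)^2+\phi(y)^2$.
\end{proof}

\section{The Liouville theorem}\label{sec:liouville}

We prove here Theorem~\ref{thm:main}~(b) by a blow-down argument. Corollary~\ref{cor:homogeneous} will show that the blow-down is a constant $p$. A second use of stability, this time with $u-p$, will show that no energy is lost in the limit.

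\begin{proof}[Proof of Theorem~\ref{thm:main}~{\rm(b)}]
If~\eqref{eq:positive} holds, we set $\tau=1$. In this case~\eqref{eq:picone} gives
\begin{equation}\label{eq:scalarstab}
\int_{\R^n}\rho\,\phi^2\le[\phi]^2\quad\text{for all }\phi\in\T .
\end{equation}
If instead $u$ is stable and $N>N_{n,s}$, we set $k=N-1\ge5$ and $\tau=1-2/k$. In both cases,
\begin{equation}\label{eq:tau}
(2\tau-1)\Lambda_{n,s}>H_{n,s}.
\end{equation}

\emph{Step 1. The energy bound.}
By~\eqref{eq:carre} and the equation,
\begin{equation}\label{eq:density}
\ds u=\rho-\rho^2+\tfrac12\fl\rho .
\end{equation}
Let $\phi(x)=\chi(x/R)$, where $\chi\in C^\infty_c(B_2)$ equals $1$ in $B_1$. Then $[\phi]^2\le CR^{n-2s}$, and~\eqref{eq:density} gives
\[
\int\ds u\,\phi^2\le\int\rho\,\phi^2+CR^{n-2s}.
\]
In the stable case, we insert this in~\eqref{eq:average}, together with $\ds\rho\le4\ds u$ and $\rho|u|^2\le1/4$. We obtain
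\[
\Big(1-\frac9{2k}\Big)\int\rho\,\phi^2\le CR^{n-2s},
\]
and the coefficient on the left is positive. In the other case we use~\eqref{eq:scalarstab}. Either way,
\begin{equation}\label{eq:growth}
\int_{B_R}\big(\rho+\ds u\big)\le CR^{n-2s}\quad\text{for all }R>0 .
\end{equation}

\emph{Step 2. The monotonicity formula.}
Let $U(x,z)$ be the Caffarelli-Silvestre extension~\cite{CS} of $u$ to $\R^{n+1}_+$. It satisfies $|U|\le1$ and $\operatorname{div}(z^{1-2s}\nabla U)=0$. On $\{z=0\}$ we have $-\kappa_sz^{1-2s}\partial_zU=\rho u$, for a constant $\kappa_s>0$. Set
\[
\Theta(R):=R^{2s-n}\Big(\frac{\kappa_s}2\int_{B_R^+}z^{1-2s}|\nabla U|^2+\frac14\int_{B_R}\rho^2\Big).
\]
The Pohozaev identity gives the standard formula
\begin{equation}\label{eq:monotonicity}
\Theta'(R)=\kappa_sR^{2s-n}\int_{\partial B_R^+\cap\{z>0\}}z^{1-2s}|\partial_rU|^2+\frac s2R^{2s-n-1}\int_{B_R}\rho^2 .
\end{equation}
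See \cite{CabreCinti,MSW} for the scalar computation. For~\eqref{eq:system}, one multiplies the $i$-th equation by $(x,z)\cdot\nabla U_i$ and adds over $i$.

Testing the extended equation with $(U-p)\chi^2$, where $|p|\le1$ and $\chi\in C_c^\infty(\R^{n+1})$, we get
\begin{equation}\label{eq:caccioppoli}
\kappa_s\int z^{1-2s}|\nabla U|^2\chi^2\le4\int_{\R^n}\rho\,\chi^2+4\kappa_s\int z^{1-2s}|U-p|^2|\nabla\chi|^2 .
\end{equation}
By~\eqref{eq:growth} and~\eqref{eq:caccioppoli}, the nondecreasing function $\Theta$ is bounded. Integrating~\eqref{eq:monotonicity} over $(R,2R)$, we deduce that
\begin{equation}\label{eq:smallpotential}
R^{2s-n}\int_{B_R}\rho^2\to0\quad\text{as }R\to\infty .
\end{equation}

\emph{Step 3. The blow-down.}
Let $R_j\to\infty$ and define
\[
u_j(x)=u(R_jx),\qquad\rho_j=1-|u_j|^2,\qquad V_j=R_j^{2s}\rho_j .
\]
Then $\fl u_j=V_ju_j$. By~\eqref{eq:growth} and~\eqref{eq:smallpotential}, on every ball $B$ we have
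\begin{equation}\label{eq:bounds}
\sup_j\int_B\big(V_j+\ds{u_j}\big)<\infty\qquad\text{and}\qquad\int_BV_j\rho_j\to0 .
\end{equation}
Along a subsequence, $u_j\to v$ a.e., with $|v|=1$, and $V_j\d x$ converges weakly to a Radon measure $\mu$.

By the Poisson formula, the extensions $U_j$ converge to the extension of $v$, locally smoothly in the open halfspace. By~\eqref{eq:monotonicity} and the boundedness of $\Theta$, we have $\partial_rU_j\to0$ in $L^2_{\rm loc}(\R^{n+1}_+)$. Hence $v$ is homogeneous of degree zero.

We claim that
\begin{equation}\label{eq:rhosmall}
\int_B\ds{\rho_j}\to0\quad\text{for every ball }B.
\end{equation}
By~\eqref{eq:carre} and the rescaled form of~\eqref{eq:density},
\[
\ds{\rho_j}\le2\rho_j\ds{u_j}-\tfrac12\fl(\rho_j^2).
\]
The last term tends to zero in the sense of distributions, since $\rho_j\to0$ a.e.\ and boundedly. For the other term, note that $\ds{u_j}\le CR_j^{2s}$ because $u$ is bounded and Lipschitz. Distinguishing whether $\rho_j\le\delta$ or not, we get
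\[
\rho_j\ds{u_j}\le\delta\ds{u_j}+C\delta^{-1}V_j\rho_j\quad\text{for every }\delta>0 .
\]
The claim now follows from~\eqref{eq:bounds}.

Let $\psi_j$ be bounded in $H^s\cap L^\infty$ and supported in a fixed ball $B$. We have $|\langle\rho_j,\psi_j\rangle|^2\le2[\psi_j]^2\int_B\ds{\rho_j}$. Therefore, by~\eqref{eq:density}, \eqref{eq:bounds}, and~\eqref{eq:rhosmall},
\begin{equation}\label{eq:replace}
\int\big(\ds{u_j}-V_j\big)\psi_j=-\int V_j\rho_j\psi_j+\tfrac12\langle\rho_j,\psi_j\rangle\to0 .
\end{equation}
We now rescale~\eqref{eq:scalarstab} or~\eqref{eq:average}, and use~\eqref{eq:replace} with $\psi_j=\phi_j^2$. This gives
\begin{equation}\label{eq:asymptotic}
\tau\int V_j\phi_j^2\le[\phi_j]^2+o(1)
\end{equation}
for every sequence $\phi_j$ that is bounded in $H^s\cap L^\infty$ and supported in a fixed ball.

\emph{Step 4. The blow-down is constant.}
By~\eqref{eq:replace}, \eqref{eq:asymptotic}, and Fatou's lemma, $v$ satisfies~\eqref{eq:taustab} for all $\phi\in C_c^\infty(\R^n)$.

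To see that $v$ is weakly $s$-harmonic, we use the conservation laws of the system, as in~\cite{MPS}. Denote components by superscripts. For a scalar $\phi\in\T$, the equation gives $\langle u_j^i,\phi u_j^l\rangle=\langle u_j^l,\phi u_j^i\rangle$. Equivalently,
\[
\iint\big(\phi(x)-\phi(y)\big)\big(u_j^i(x)u_j^l(y)-u_j^l(x)u_j^i(y)\big)K(x-y)\d x\d y=0 .
\]
The second factor converges a.e.\ and is bounded in $L^2(Q(B),K\d x\d y)$ for every ball $B$. Hence it converges weakly, and the identity also holds for $v$.

We take $\phi=\chi v^l$, with $\chi\in C_c^\infty(\R^n)$, and add over $l$. Since $|v|=1$, the integrand becomes $K(x-y)$ times
\[
\big(\chi(x)-\chi(y)\big)\big(v^i(x)-v^i(y)\big)-\tfrac12|v(x)-v(y)|^2\big(\chi(x)v^i(x)+\chi(y)v^i(y)\big).
\]
This proves~\eqref{eq:weak}. By~\eqref{eq:tau} and Corollary~\ref{cor:homogeneous}, $v$ is a constant $p\in\Sp^{N-1}$.

\emph{Step 5. No energy is lost.}
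Fix $\chi\in C_c^\infty(\R^n)$. By dominated convergence,
\[
\int V_ju_j\chi^2=\int u_j\,\fl(\chi^2)\to p\int\fl(\chi^2)=0 .
\]
We have $|u_j-p|^2=2-\rho_j-2u_j\cdot p$ and $u_j\cdot(u_j-p)=1-\rho_j-u_j\cdot p$. Thus, using~\eqref{eq:bounds},
\[
\int V_j|u_j-p|^2\chi^2\to2\int\chi^2\d\mu\qquad\text{and}\qquad\int V_j\,u_j\cdot(u_j-p)\,\chi^2\to\int\chi^2\d\mu .
\]
On the other hand, by the equation,
\begin{align*}
[(u_j-p)\chi]^2&=\int V_j\,u_j\cdot(u_j-p)\,\chi^2\\
&\quad+\frac12\iint\big(u_j(x)-p\big)\cdot\big(u_j(y)-p\big)\big(\chi(x)-\chi(y)\big)^2K(x-y)\d x\d y,
\end{align*}
and the double integral tends to zero. Applying~\eqref{eq:asymptotic} to each component of $(u_j-p)\chi$, we find
\[
2\tau\int\chi^2\d\mu\le\int\chi^2\d\mu .
\]
Since $\tau>1/2$, we conclude that $\mu=0$.

Finally, $U_j\to p$ pointwise and $\mu=0$. The rescaled form of~\eqref{eq:caccioppoli}, together with~\eqref{eq:smallpotential}, gives $\Theta(R_j)\to0$. As $\Theta$ is nonnegative and nondecreasing, it vanishes identically. Hence $u$ is constant.
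\end{proof}

\section{Nonconstant minimizers above the critical dimension}\label{sec:existence}

In this section we prove Theorem~\ref{thm:main}~(c). We assume that $\Lambda_{n,s}\le H_{n,s}$. By~\eqref{eq:ns} we have $n\ge4$, and so $\gamma>1$. We write $\hat x=x/|x|$.

We first show that, in any ball, the minimizer with exterior datum $(\hat x,0)$ does not use the last direction of the target. For $s=1$ and $n\ge7$ this is a result of Ignat, Nguyen, Slastikov, and Zarnescu~\cite{INSZ1}. We follow their strategy, with the following kernel comparison in place of a local computation. For $t>0$, $t\ne1$, let
\[
k_0(t)=\int_{\Sp^{n-1}}K(e_1-t\theta)\d\theta,\qquad k_1(t)=\int_{\Sp^{n-1}}\theta_1K(e_1-t\theta)\d\theta .
\]

\begin{lemma}\label{lem:kernels}
We have $k_1>0$. Moreover, $k_1(t)-t^{-\gamma}k_0(t)$ is negative for $t<1$ and positive for $t>1$.
\end{lemma}

\begin{proof}
The kernel is increasing in $\theta_1$, so $0<k_1<k_0$. This settles the case $t<1$.

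For $t>1$, the kernel is a multiple of $|\theta-e_1/t|^{-n}\,|\theta-e_1/t|^{-2s}$. The first factor is a multiple of the Poisson kernel of the unit ball at the point $e_1/t$, and the mean of $\theta_1$ with respect to it is $1/t$. The second factor is increasing in $\theta_1$. By Chebyshev's correlation inequality, $k_1/k_0\ge1/t>t^{-\gamma}$.
\end{proof}

\begin{proposition}\label{prop:flatminimizer}
Let $R>0$ and $\Omega=B_R$. Among maps into $\R^{n+1}$ equal to $(\hat x,0)$ in $B_R^c$, the energy $\E$ has a unique minimizer. It has the form $(f(|x|)\hat x,0)$.
\end{proposition}

\begin{proof}
\emph{Step 1. A monotone profile.}
For a profile $f$ with $f=1$ in $[R,\infty)$, write $\E(f\hat x)=\mathcal K(f)+\mathcal P(f)$, where $\mathcal P$ is the potential term. The class of profiles with finite energy is nonempty, since $n>2s$.

After integration in the angular variables, the integrand of $\mathcal K$ is a positive multiple of
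\[
\big(f(r)^2+f(r')^2\big)k_0(r'/r)-2f(r)f(r')\,k_1(r'/r).
\]
Since $k_1>0$, we have $\mathcal K(|f|)\le\mathcal K(f)$ and
\begin{equation}\label{eq:submodular}
\mathcal K(\max\{f,\tilde f\})+\mathcal K(\min\{f,\tilde f\})\le\mathcal K(f)+\mathcal K(\tilde f).
\end{equation}
The direct method gives a minimizing profile with $0\le f\le1$. By symmetric criticality, $w=f\hat x$ solves the system in $B_R$. Therefore $w$ is smooth in $B_R$, and $f(0)=0$.

Let $\ell>1$. The profile $f_\ell(r)=f(\ell r)$ minimizes $\mathcal K+\ell^{2s}\mathcal P$ among profiles equal to $1$ in $[R/\ell,\infty)$. We compare $f$ with $f_-=\min\{f,f_\ell\}$, and $f_\ell$ with $f_+=\max\{f,f_\ell\}$. Adding the two inequalities and using~\eqref{eq:submodular}, we get
\[
\mathcal P(f)-\mathcal P(f_-)\le\ell^{2s}\big(\mathcal P(f_+)-\mathcal P(f_\ell)\big).
\]
The left-hand side equals $\mathcal P(f_+)-\mathcal P(f_\ell)$. Hence $\mathcal P(f_+)\ge\mathcal P(f_\ell)$. Since the potential is strictly decreasing in $[0,1]$, this forces $f_+=f_\ell$. Thus $f$ is nondecreasing.

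Moreover, $f>0$ in $(0,R)$. Otherwise $w$ would vanish near some point $x\neq0$. There we would have $\hat x\cdot\fl w(x)<0$ because $k_1>0$, contradicting the equation.

\emph{Step 2. A positive supersolution.}
Let $\rho=1-f^2$ and $\varphi=f(|x|)|x|^{-\gamma}$. By~\eqref{eq:powers}, for $0<r=|x|<R$,
\begin{align*}
\fl\varphi(x)&=H_{n,s}r^{-2s-\gamma}f(r)+\PV\int\big(f(r)-f(|y|)\big)|y|^{-\gamma}K(x-y)\d y,\\
\rho f=\hat x\cdot\fl w(x)&=\Lambda_{n,s}r^{-2s}f(r)+\PV\int\big(f(r)-f(|y|)\big)\,\hat x\cdot\hat y\,K(x-y)\d y .
\end{align*}
We multiply the second identity by $r^{-\gamma}$ and subtract it from the first. The resulting integral converges absolutely, and in polar coordinates we obtain
\begin{align*}
r^{2s+\gamma}\big(\fl\varphi-\rho\varphi\big)&=(H_{n,s}-\Lambda_{n,s})f(r)\\
&\quad+\int_0^\infty\big(f(tr)-f(r)\big)\big(k_1(t)-t^{-\gamma}k_0(t)\big)t^{n-1}\d t .
\end{align*}
By Step 1 and Lemma~\ref{lem:kernels}, the integrand is nonnegative, and it is positive for small $t$. Therefore
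\[
q:=\varphi^{-1}\fl\varphi-\rho>0\quad\text{in }B_R\setminus\{0\}.
\]

The computation leading to~\eqref{eq:picone} now gives
\[
[\xi]^2-\int\rho|\xi|^2\ge\int q|\xi|^2\quad\text{for all }\xi\in C_c^\infty(B_R\setminus\{0\};\R^{n+1}).
\]
Points have zero $H^s$ capacity. Thus, by density and Fatou's lemma, the inequality holds for all $\xi\in\T$ vanishing in $B_R^c$. By~\eqref{eq:excess}, $(w,0)$ is the unique minimizer.
\end{proof}

We now tilt the exterior datum so as to prescribe the value at the origin. A similar continuity argument is used in~\cite{LWW} for the scalar local equation.

\begin{proof}[Proof of Theorem~\ref{thm:main}~{\rm(c)}]
It suffices to treat $N=n+1$, since we can insert zero components. Fix $R>0$. For $\varepsilon\in[0,1]$, let
\[
g_\varepsilon=\big(\sqrt{1-\varepsilon^2}\,\hat x,\ \varepsilon\big),
\]
and let $u^\varepsilon$ minimize $\E$ in $B_R$ with exterior datum $g_\varepsilon$. Then $|u^\varepsilon|\le1$. Replacing the last component $h$ by $|h|$, we may assume that $h\ge0$.

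Let $\varepsilon>0$. Testing $\fl h=\rho h\ge0$ with $(\varepsilon-h)^+$ gives $h\ge\varepsilon$. Hence $u^\varepsilon$ is the unique minimizer, by Lemma~\ref{lem:calibration}. For $\varepsilon=0$ the minimizer is unique by Proposition~\ref{prop:flatminimizer}.

By uniqueness, the first $n$ components of $u^\varepsilon$ are odd in $x$. Therefore $u^\varepsilon(0)=\sigma(\varepsilon)e_{n+1}$ for some number $\sigma(\varepsilon)$. We have $\sigma(0)=0$ by Proposition~\ref{prop:flatminimizer}, and clearly $\sigma(1)=1$.

The function $\sigma$ is continuous. Indeed, let $\varepsilon_i\to\varepsilon$. The maps $u^{\varepsilon_i}-g_{\varepsilon_i}$ are bounded in $H^s$. By lower semicontinuity and comparison with $u^\varepsilon-g_\varepsilon+g_{\varepsilon_i}$, every limit of $u^{\varepsilon_i}$ is a minimizer with datum $g_\varepsilon$, and so it equals $u^\varepsilon$. By interior H\"older estimates, the convergence is locally uniform in $B_R$.

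Given $t\in(0,1)$, we thus find a solution in $B_R$ with modulus at most $1$, positive last component, and value $te_{n+1}$ at the origin. Let $R\to\infty$. By interior estimates, a subsequence converges locally uniformly to a solution $u$ of~\eqref{eq:system} with $u_{n+1}\ge0$ and $u(0)=te_{n+1}$.

At a zero of $u_{n+1}$ we would have $\fl u_{n+1}<0$, contradicting the equation. Hence~\eqref{eq:positive} holds, and $u$ is a minimizer by part~(a). Finally, $u$ is not constant, because constant solutions have modulus $0$ or $1$.
\end{proof}

\section{The regularity of fractional harmonic maps}\label{sec:harmonic}

We will use the following facts, proved in \cite{MPS} (see Section~7 there for tangent maps). Let $u$ be a minimizing $s$-harmonic map in $\Omega$. A \emph{tangent map} at $x_0$ is an $L^2_{\rm loc}$ limit of $u(x_0+r_j\,\cdot)$ with $r_j\to0$.
\begin{itemize}
\item The map $u$ satisfies~\eqref{eq:weak} in $\Omega$, and it is smooth in $\Omega\setminus\operatorname{sing}(u)$.
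\item At each point of $\operatorname{sing}(u)$ there are tangent maps. They are weakly $s$-harmonic, homogeneous of degree zero, and nonconstant.
\item The set of singular points at which no tangent map is invariant along a subspace of dimension $j+1$ has Hausdorff dimension at most $j$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:harmonic}]
\emph{Step 1. The stability inequality.}
Let $u$ be weakly $s$-harmonic, and let $w$ be a sphere-valued competitor. Since $2u\cdot(w-u)=-|w-u|^2$, equation~\eqref{eq:weak} gives
\begin{equation}\label{eq:sphereexcess}
\E(w)-\E(u)=\frac12\Big([w-u]^2-\int\ds u\,|w-u|^2\Big).
\end{equation}
Let $u$ be minimizing, and let $\xi\in\T$ be supported in $\Omega$ and satisfy $\xi\cdot u=0$. We take $w=\sqrt{1-t^2|\xi|^2}\,u+t\xi$ and let $t\to0$. This yields
\begin{equation}\label{eq:spherestab}
\int\ds u\,|\xi|^2\le[\xi]^2 .
\end{equation}

Assume first that $u_N\ge0$. The map
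\[
(y',y_N,y_{N+1})\mapsto\Big(y',\sqrt{y_N^2+y_{N+1}^2}\Big)
\]
is $1$-Lipschitz from $\Sp^N$ to $\Sp^{N-1}$, and it sends $(u,0)$ to $u$. Hence $(u,0)$ is minimizing among maps into $\Sp^N$. We apply~\eqref{eq:spherestab} to this map with $\xi=\phi e_{N+1}$, and obtain
\begin{equation}\label{eq:tauu}
\tau\int\ds u\,\phi^2\le[\phi]^2\quad\text{for all }\phi\in C_c^\infty(\Omega),
\end{equation}
with $\tau=1$.

Assume instead that $N>N_{m,s}$. We apply~\eqref{eq:spherestab} to the fields $\xi_i$ of Lemma~\ref{lem:average}, now with $\rho\equiv0$. This gives~\eqref{eq:tauu} with $\tau=1-2/(N-1)$.

In both cases $(2\tau-1)\Lambda_{m,s}>H_{m,s}$. By Lemma~\ref{lem:dimension}, the same inequality holds in all dimensions between $2$ and $m$.

\emph{Step 2. Tangent maps.}
By scaling and Fatou's lemma, every tangent map $v$ satisfies~\eqref{eq:tauu} in $\R^n$. If $n\le m$, then $v$ is constant by Corollary~\ref{cor:homogeneous}. Hence there are no singular points.

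Let $n>m$, and suppose that $v$ depends only on $x'\in\R^m$. Write $x=(x',x'')$. Integrating $K$ in $x''$ gives the kernel of $\fl$ in $\R^m$. Thus $v$ is weakly $s$-harmonic in $\R^m$, with the same energy density.

We test~\eqref{eq:tauu} with $\phi(x')\chi_L(x'')$, where $\chi_L=\chi(\cdot/L)$. Since $|\xi|^{2s}\le|\xi'|^{2s}+|\xi''|^{2s}$,
\[
[\phi\chi_L]^2\le[\phi]^2\|\chi_L\|^2_{L^2}+\|\phi\|^2_{L^2}[\chi_L]^2 .
\]
Dividing by $\|\chi_L\|^2_{L^2}$ and letting $L\to\infty$, we obtain~\eqref{eq:tauu} in $\R^m$. By Corollary~\ref{cor:homogeneous}, $v$ is constant.

Therefore, at a singular point, no tangent map is invariant along a subspace of dimension $n-m$. This gives $\dim_{\mathcal H}\operatorname{sing}(u)\le n-m-1$.

\emph{Step 3. Optimality.}
Here we argue as in~\cite{JK}. Let $d=n_s+1$ and $u=(x'/|x'|,0)$, with $x'\in\R^d$. By~\eqref{eq:powers} and~\eqref{eq:carre}, $u$ is weakly $s$-harmonic and $\ds u=\Lambda_{d,s}|x'|^{-2s}$. We have $\Lambda_{d,s}\le H_{d,s}$. The Hardy inequality~\eqref{eq:hardy} in the variable $x'$, together with $|\xi'|\le|\xi|$, shows that the right-hand side of~\eqref{eq:sphereexcess} is nonnegative. Hence $u$ is minimizing.
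\end{proof}

\appendix

\section{The values of the critical dimension}\label{app:dimension}

In this appendix we justify~\eqref{eq:ns}.

\begin{lemma}\label{lem:dimension}
The ratio $\Lambda_{n,s}/H_{n,s}$ is strictly decreasing in $n\ge2$. For all $s\in(0,1)$, it is larger than $1$ if $n\le3$ and smaller than $1$ if $n\ge7$. For $n=4,5,6$ there are numbers $0<s_4<s_5<s_6<1$ such that the ratio is smaller than $1$ for $s<s_n$ and larger than $1$ for $s>s_n$.
\end{lemma}

\begin{proof}
Let $\psi=\Gamma'/\Gamma$. Then $\log(\Lambda_{n,s}/H_{n,s})=\int_0^sh_n(t)\d t$, where
\[
h_n(t)=\psi\Big(\frac12+t\Big)+\psi\Big(\frac{n+1}2-t\Big)-\psi\Big(\frac n4+\frac t2\Big)-\psi\Big(\frac n4-\frac t2\Big).
\]
The function $\psi'$ is positive and decreasing. By the duplication formula,
\[
\psi'(2y)=\tfrac14\big(\psi'(y)+\psi'(y+\tfrac12)\big)<\tfrac12\psi'(y).
\]
Taking $y=\frac{n+1}4-\frac t2$, we get $\frac12\psi'(\frac{n+1}2-t)<\frac14\psi'(\frac n4-\frac t2)$. Hence $\partial_nh_n<0$, which proves the first claim.

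Next,
\[
h_n'(t)=\psi'\Big(\frac12+t\Big)-\psi'\Big(\frac{n+1}2-t\Big)+\frac12\Big(\psi'\Big(\frac n4-\frac t2\Big)-\psi'\Big(\frac n4+\frac t2\Big)\Big).
\]
This is positive for $t\in(0,1)$ with $t\le n/4$.

For $n=3$ we have $h_3(0)=1+4\log2-\pi>0$, so $h_3>0$ in $[0,3/4]$. For $t\ge1/2$ we have $\frac12+t\ge\frac34+\frac t2$ and $2-t>\frac34-\frac t2$, so $h_3>0$ there as well.

For $n\ge4$, the function $s\mapsto\log(\Lambda_{n,s}/H_{n,s})$ is strictly convex in $[0,1]$. It vanishes at $s=0$, and its value at $s=1$ is $\log\big(4(n-1)/(n-2)^2\big)$. This value is negative for $n\ge7$ and positive for $n=4,5,6$. Moreover,
\[
h_n(0)\le h_4(0)=\tfrac83-4\log2<0 .
\]
The remaining claims follow, and the numbers $s_n$ are ordered by the monotonicity in $n$.
\end{proof}

For $s=1/2$ we have $\Lambda_{5,1/2}=16/(3\pi)>\pi/2=H_{5,1/2}$. On the other hand, $\Lambda_{6,1/2}=15/8$, while $H_{6,1/2}=2\,\Gamma(7/4)^2/\Gamma(5/4)^2>2$. Thus $n_{1/2}=5$.

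\end{document}
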